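\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Sharp lifespan in Schwarzschild and Kerr metrics]{Sharp lifespan for the semilinear wave equation in Schwarzschild and Kerr metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\square_gu=|u|^p$ outside a Schwarzschild or subextremal Kerr black hole. For every $p\in\,]1,1+\sqrt2]$ and all non-trivial smooth compactly supported data of small amplitude, the solution blows up, and we find the exact order of its lifespan. No sign, symmetry or location is imposed on the data. For non-negative data we also prove blow up at every amplitude.
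\end{abstract}
\maketitle

\section{Introduction}

Fix $M>0$ and $|a|<M$, and set
\[
\Delta=r^2-2Mr+a^2,\qquad \varpi=r^2+a^2,\qquad \Sigma=r^2+a^2\cos^2\theta .
\]
Let $r_-<r_+$ be the roots of $\Delta$ and let $\Omega=\,]r_+,\infty[\,\times\Sp$. The exterior of the Kerr black hole is the manifold $\R\times\Omega$ with the metric
\[
g=dt^2-\frac{2Mr}{\Sigma}(dt-a\sin^2\theta\,d\varphi)^2-\frac\Sigma\Delta dr^2-\Sigma\,d\theta^2-\varpi\sin^2\theta\,d\varphi^2 .
\]
The Schwarzschild metric is the case $a=0$. The wave operator is given by
\begin{equation}\label{box}
\Sigma\,\square_g=\frac1\Delta(\varpi\partial_t+a\partial_\varphi)^2-\partial_r\Delta\partial_r-2a\partial_t\partial_\varphi-Q,
\end{equation}
where $Q=\Delta_{\Sp}+a^2\sin^2\theta\,\partial_t^2$. We are interested in the lifespan $T(\ep)$ of the real solution of
\begin{equation}\label{CP}
\square_gu=|u|^p,\qquad u(0)=\ep u_0,\quad \partial_tu(0)=\ep u_1 .
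\end{equation}
If $T(\ep)<\infty$, then $u$ is unbounded on $[0,T(\ep)[\,\times\Omega$ (see section \ref{s2}).

In Minkowski space $\R^{1+3}$ the critical power is $1+\sqrt2$, by John \cite{J} and Schaeffer \cite{S}. Lindblad \cite{L} and Zhou \cite{Z} showed that $T(\ep)$ is of order $\ep^{-\beta}$ for $1<p<1+\sqrt2$, where
\[
\beta=\frac{p(p-1)}{1+2p-p^2},
\]
and that $\log T(\ep)$ is of order $\ep^{-p(p-1)}$ for $p=1+\sqrt2$. These proofs rely on the positivity of the fundamental solution, which is lost on a black hole.

Blow up in Schwarzschild metric was first studied by Catania and Georgiev \cite{CG}, for $1<p<1+\sqrt2$ and non-negative radial data whose position depends on their size. Fixed non-negative data were treated by Lin, Lai and Ming \cite{LLM} for $p\le2$. For radial data of this kind and $2\le p\le1+\sqrt2$, Lai and Zhou \cite{LZ} proved the same upper bounds for $T(\ep)$ as in the flat case; they left open the optimality of the critical one. In Kerr metric, Liu and Wang \cite{LW} obtained the bound $C\ep^{-\beta}$ for $p<1+\sqrt2$, for a special family of data which move to spatial infinity as $\ep\to0$.

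On the existence side, Lindblad, Metcalfe, Sogge, Tohaneanu and Wang \cite{LMSTW} proved that small solutions are global for $p>1+\sqrt2$ and $|a|\ll M$; see also \cite{MW}. On the same backgrounds, Wang \cite{W} and Dai, Fang and Wang \cite{DFW} proved $T(\ep)\ge c\ep^{-\beta}$ for $2\le p<1+\sqrt2$. At the critical power they reached $\exp(c\ep^{-2\sqrt2})$, while the upper bound of \cite{LZ} is $\exp(C\ep^{-2-\sqrt2})$.

Our main result determines the order of the lifespan in all cases.

\begin{teo}\label{main}
Let $|a|<M$, $p>1$, and let $u_0,u_1\in C_0^\infty(\Omega)$ be not both zero. There are $\ep_0,c,C>0$ such that, for $0<\ep\le\ep_0$,
\begin{alignat*}{2}
c\,\ep^{-\beta}\le\;& T(\ep)\le C\ep^{-\beta}&\qquad&\text{if }1<p<1+\sqrt2,\\
\exp\big(c\,\ep^{-p(p-1)}\big)\le\;& T(\ep)\le\exp\big(C\ep^{-p(p-1)}\big)&&\text{if }p=1+\sqrt2,\\
&T(\ep)=\infty&&\text{if }p>1+\sqrt2 .
\end{alignat*}
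\end{teo}

To our knowledge, the critical lower bound, the lower bound for $p<2$ and the blow up for arbitrary data are new even for $a=0$. For $a\neq0$ we know of no earlier blow up result at the critical power, or for fixed compactly supported data of small amplitude. The third line comes with the proof; it is what \cite{LMSTW,MW} lead one to expect once local energy decay is known for $|a|<M$.

Under a sign condition the amplitude plays no role. The next theorem covers the data of \cite{CG}, wherever they are placed.

\begin{teo}\label{large}
Let $|a|<M$ and $1<p\le1+\sqrt2$. Let $(u_0,u_1)\in H^2\times H^1$ have compact support in $\Omega$, with $u_0+u_1\ge0$ and $u_0+u_1\not\equiv0$. Then $T(\ep)<\infty$ for every $\ep>0$.
\end{teo}

We do not treat the extremal case $|a|=M$, and we do not decide whether all large data without a sign condition blow up, as they do in \cite{J}.

For the lower bounds we follow \cite{LMSTW,W} in using local energy decay near the black hole and a separate estimate far from it. The far estimate is different. We measure $ru$ in $L^p$ of time at each fixed radius, and we bound it frequency by frequency through a radial equation. The Hardy--Littlewood inequality then produces the critical loss $(\log T)^{1/p}$, which is the one needed for the sharp lifespan.

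For the upper bounds we use test functions, in the spirit of \cite{YZ,ZH,ISW}. They are cut off along a harmonic time function, a time reverse of the one in \cite{CS}, and this removes the difficulty at the horizon for small $p$. The sign condition is replaced by the fact that every non-zero linear wave with data in $C_0^\infty(\Omega)$ radiates to null infinity (lemma \ref{rad}). Related support theorems for $a=0$ are due to Baskin and Wang \cite{BW}. Three lemmas on the linear equation are proved in the appendix.

\section{Reformulation of the problem and local existence}\label{s2}

The constants in $\ls$ and $\approx$ may depend on $M$, $a$, the data and the fixed exponents, but not on $\ep$, $T$ or the frequencies. We write $p'=p/(p-1)$ and $dV=\Sigma\,dt\,dr\,d\omega$.

Let $s$ be the Regge--Wheeler coordinate, $ds/dr=\varpi/\Delta$. It ranges over $\R$, $s=r+O(\log r)$ at infinity, and $\Delta$ decays exponentially as $s\to-\infty$. Put $Q_\lambda=\Delta_{\Sp}-a^2\lambda^2\sin^2\theta$, and let $e(\omega)$ satisfy $-Q_\lambda e=\Lambda e$ and $\partial_\varphi e=ime$. By \eqref{box},
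\begin{equation}\label{sep}
\Delta\varpi^{-3/2}\Sigma\,\square_g\big(\varpi^{-1/2}y(s)e^{-i\lambda t}e(\omega)\big)=\big(-y''+(V-\lambda^2)y\big)e^{-i\lambda t}e(\omega),
\end{equation}
where
\[
V=\frac{\Delta\Lambda+4Mar\lambda m-a^2m^2}{\varpi^2}+V_1,\qquad
V_1=\frac{\Delta\big(a^2\Delta+2Mr(r^2-a^2)\big)}{\varpi^4}>0 .
\]
For real $\lambda$ we have $m^2\le\Lambda$ and $2|a\lambda m|\le\Lambda$, because $-\Delta_{\Sp}\ge m^2/\sin^2\theta$ on the $m$-th azimuthal mode. Hence there is a large $s_1\ge1$, independent of $(\lambda,m,\Lambda)$, such that
\begin{equation}\label{V}
V\approx\Lambda s^{-2}+s^{-3},\qquad V\le-sV'\qquad\text{for }s\ge s_1 .
\end{equation}

Choose $r_0>r_+$ close to $r_+$; in particular, the causal future of the data should lie in $r>r_0$ for $0\le t\le1$. Set $\tau=t+h_0(r)$ and $\tilde\varphi=\varphi+h_1(r)$, where $h_0=h_1=0$ for $r\ge r_0$ and $(h_0',h_1')$ is $(\varpi/\Delta-1,\,a/\Delta)$ times a cutoff with values in $[0,1]$, equal to $1$ near $r_+$. Then $\tau\le t$. In these coordinates $g$ extends smoothly to $\mathcal M=\R_\tau\times[r_+,\infty[\,\times\Sp$, with space-like slices $\tau=\text{const}$. We denote by $\cG F$ the forward solution of $\square_gu=F$ in $\mathcal M$.

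We also set $t^\sharp=\tau-b(r)$, where $b=0$ below a large radius, and beyond it $0\le b'\le(1-r^{-3/2})\varpi/\Delta$, with equality on the right for large $r$. Then $dt^\sharp$ is time-like and $t^\sharp=t-s+O(1)$ for large $r$. So each set $\{\tau\le T,\ t^\sharp\le N\}$ contains its causal past, and $\cG F$ is supported in $t^\sharp\ge-C$ if $F$ has compact support.

We shall use three known estimates.

\smallskip
(A) \emph{Local energy decay} (Dafermos, Rodnianski and Shlapentokh-Rothman \cite[Theorem 3.1]{DRS}). If $\square_gu=0$ for $\tau\ge0$, with compactly supported data, then for every $R$
\[
\int_{\tau\ge0,\,r\le R}\big(|u|^2+|\partial_ru|^2\big)dV\le C_R\int_{\tau=0}\Big(|\partial_\tau u|^2+|\partial_ru|^2+\frac{|\nabla_\omega u|^2}{r^2}\Big)r^2dr\,d\omega .
\]
The estimate of \cite{DRS} controls all first derivatives near the horizon and the Boyer--Lindquist radial derivative in the trapped region, hence our $\partial_r$.

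\smallskip
(B) \emph{Price's law} (Hintz \cite[Theorem 1.2]{H} and its version for smooth forcing; see also Tataru \cite{T}). Let $F\in C_0^\infty(\mathcal M)$ and $u=\cG F$. For any product $\Gamma$ of $\partial_\tau$ and rotation fields,
\[
|\Gamma u|\le C_{F,\Gamma}\,r^{-1}\langle t^\sharp\rangle^{-2},\qquad
|(\partial_t+\partial_s)u|\le C_F\,r^{-2}\langle t^\sharp\rangle^{-2},
\]
the second bound holding for large $r$.

\smallskip
(C) \emph{Composition} (Kateb \cite{K}; see also \cite{B}). Fix once and for all
\[
3/2<\gamma<\min(2,\,p+1/2).
\]
Then $\||f|^p\|_{H^\gamma(\R^d)}\ls\|f\|_{L^\infty}^{p-1}\|f\|_{H^\gamma(\R^d)}$ for real $f$.

\smallskip
The local theory for \eqref{CP} is standard, since $\||u|^p\|_{H^1}\ls\|u\|_{L^\infty}^{p-1}\|u\|_{H^1}$ and $H^2\subset L^\infty$. Compactly supported data in $H^2\times H^1$ give a maximal solution
\[
u\in\textstyle\bigcap_{k=0}^2C^k([0,T(\ep)[;H^{2-k}),
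\]
compactly supported in $\Omega$ on bounded time intervals, and it can be continued as long as it stays bounded. Uniqueness holds among locally bounded solutions of locally finite energy, in any region containing its causal past.

It is convenient to turn the data into a source. Let $\kappa(t)\in[0,1]$ vanish for $t\le1/3$ and equal $1$ for $t\ge2/3$, with $\kappa$ and $\kappa^p$ smooth. If $T(\ep)>1$, then $U=\kappa u$ is the forward solution of
\begin{equation}\label{fw}
\square_gU=|U|^p+G,\qquad G=(\kappa-\kappa^p)|u|^p+[\square_g,\kappa]u .
\end{equation}
For smooth data, let $w$ solve $\square_gw=0$ on $\R\times\Omega$ with data $(u_0,u_1)$, and put
\[
G_0=[\square_g,\kappa]w\in C_0^\infty,\qquad v=\kappa w=\cG G_0 .
\]

\begin{lemma}\label{loc}
For smooth data and small $\ep$ we have $T(\ep)>1$ and $G=\ep G_0+G_1$, where $G_1$ is supported in a fixed compact set and $\|G_1\|_{H^\gamma(\mathcal M)}\ls\ep^p$.
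\end{lemma}

\begin{proof}
By (C) and the energy estimates, the usual iteration on $[0,1]$ is bounded by $C\ep$ in $C^0H^{\gamma+1}\cap C^1H^\gamma$ and contracts in the energy norm. The difference $\tilde u=u-\ep w$ is $O(\ep^p)$ in the same space. By the equation, $\partial_t^2\tilde u$ and $\partial_t^3\tilde u$ are $O(\ep^p)$ in $L^\infty H^{\gamma-1}$ and $L^\infty H^{\gamma-2}$ respectively. Since $\langle\lambda\rangle^\gamma\ls\langle\xi\rangle^\gamma+\lambda^2\langle\xi\rangle^{\gamma-2}$, the function $\tilde u$ and its first derivatives are $O(\ep^p)$ in $H^\gamma$ of space-time, locally in $0<t<1$. Likewise $u=O(\ep)$ in $H^\gamma\cap L^\infty$. Now use (C) with $d=4$ in $G_1=(\kappa-\kappa^p)|u|^p+[\square_g,\kappa]\tilde u$.
\end{proof}

\section{Long time existence with small initial data}

Let $\cC=\R_\tau\times\Sp$ and $I_k=[r_++k,r_++k+1]$, $k\ge0$. Take $\eta\in C_0^\infty(]-1,1[)$ such that the translates $\eta_n=\eta(\tau-n)$, $n\in\mathbb Z$, add up to $1$. Define
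\begin{gather*}
[u]_n(r)=\|\eta_nu(\cdot,r,\cdot)\|_{H^\gamma(\cC)},\\
\|u\|_q=\sup_k\,(1+k)\Big(\sum_n\sup_{I_k}\,[u]_n^q\Big)^{1/q},\qquad
|F|_k=\sum_n\big\|[F]_n\big\|_{L^2(I_k)} .
\end{gather*}
We have $\sum_n[u]_n^2\approx\|u(\cdot,r,\cdot)\|^2_{H^\gamma(\cC)}$, and $\|u\|_q$ is non-increasing in $q$. As $\dim\cC=3<2\gamma$, the Sobolev embedding and (C) give
\begin{equation}\label{alg}
r|u|\ls\|u\|_q,\qquad [\,|u|^p]_n\ls\sum_{|n'-n|\le1}[u]_{n'}^p .
\end{equation}
By (B), $\|v\|_1<\infty$. For $T\ge2$ put
\[
L_q(T)=\begin{cases}T^{2+1/q-p}&\text{if }p<2+1/q,\\ (\log T)^{1/q}&\text{if }p=2+1/q,\\ 1&\text{if }p>2+1/q.\end{cases}
\]

\begin{prop}\label{lin}
Let $2\le q<3$. If $F$ has compact support in $\mathcal M\cap\{r\le T\}$ and $|F|_k\le B(1+k)^{-p}$ for all $k$, then $\|\cG F\|_q\ls BL_q(T)$.
\end{prop}

\begin{proof}
By density in $L^2_rH^\gamma(\cC)$ we may suppose that $F$ is smooth. Write $u=\cG F$ and $L=L_q(T)$.

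\emph{Step 1: bounded $r$.} Fix $R$ well beyond the radius where $s=2s_1$. Let $\tilde\eta_n=\eta_{n-1}+\eta_n+\eta_{n+1}$ and consider the map
\[
f\longmapsto(u_f,\partial_ru_f),\qquad u_f=\cG(\tilde\eta_n1_{I_k}f).
\]
By (A) and Duhamel's formula, it is bounded from $L^2(I_k;L^2(\cC))$ to $L^2([r_+,R];L^2(\cC))$ with norm $\ls1+k$. The operator $\mathcal A=1-\partial_\tau^2-Q$ is elliptic on $\cC$ and commutes with $\Sigma\square_g$ and with $\partial_r$. Thus $\square_g\mathcal Au_f=\Sigma^{-1}\mathcal A(\Sigma\tilde\eta_n1_{I_k}f)$, and the same bound holds with $H^2(\cC)$ in place of $L^2(\cC)$. By interpolation it holds with $H^\gamma(\cC)$. Taking $f=\eta_nF$ and summing, we get
\begin{equation}\label{near}
\|(u,\partial_ru)\|_{L^2([r_+,R];H^\gamma(\cC))}\ls\sum_k(1+k)|F|_k\ls B\sum_{k\le T}(1+k)^{1-p}\ls BL .
\end{equation}
With the Sobolev inequality in $r$, this bounds the terms of $\|u\|_q$ with $I_k\subset[r_+,R]$.

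\emph{Step 2: separation of variables for large $r$.} Let $\chi(s)$ vanish for $s\le s_1$ and equal $1$ for $s\ge2s_1$. Put $\psi=\chi\varpi^{1/2}u$ and
\[
S^0=-2\chi'\partial_s(\varpi^{1/2}u)-\chi''\varpi^{1/2}u,\qquad S^1=\chi\Delta\varpi^{-3/2}\Sigma F .
\]
Let $\hat\psi=\int e^{i\lambda t}\psi\,dt$, which converges by (B). For $\lambda\ne0$, expand $\hat\psi(\lambda,s)$ in an orthonormal basis of joint eigenfunctions of $Q_\lambda$ and $\partial_\varphi$. By \eqref{sep}, each coefficient $y$ solves
\begin{equation}\label{ode}
-y''+(V-\lambda^2)y=f,\qquad y(s_1)=0,\qquad \lim_{s\to\infty}(y'-i\lambda y)=0,
\end{equation}
where $f$ is the coefficient of $\hat S^0+\hat S^1$. The condition at infinity comes from (B). By lemma \ref{odel} this problem is uniquely solvable, so $\psi=\psi^0+\psi^1$, where $\psi^i$ is obtained by solving \eqref{ode} with the source $\hat S^i$.

On $\Sp$ we use the norm $\|f\|_\lambda=\|(1+\lambda^2-Q_\lambda)^{\gamma/2}f\|_{L^2}$. It is equivalent to the $H^\gamma(\Sp)$ norm for $|\lambda|\le1$, and $\int\|\hat f(\lambda)\|_\lambda^2d\lambda\approx\|f\|^2_{H^\gamma(\cC)}$ for functions on $\cC$. With $\rho$ running over the numbers $2^js_1$, $j\ge0$, set
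\[
N^i_\rho(\lambda)^2=\rho\int_\rho^{2\rho}\|\hat S^i(\lambda,s)\|_\lambda^2\,ds,\qquad
D^i(\lambda)=\sum_\rho\frac{\rho\,N^i_\rho(\lambda)}{(1+|\lambda|\rho)^{2/3}} .
\]
Let $I\subset[s_1,\infty[$ be the $s$-interval corresponding to one of the remaining $I_k$. Lemma \ref{odel} and Minkowski's inequality give
\begin{equation}\label{res}
\int_I\Big(\|\hat\psi^i\|_\lambda^2+\langle\lambda\rangle^{-2}\|\partial_s\hat\psi^i\|_\lambda^2\Big)ds\ls D^i(\lambda)^2 .
\end{equation}

The function $N^0_\rho$ vanishes unless $\rho=s_1$, and $\|N^0_{s_1}\|_{L^2(\R)}\ls BL$ by \eqref{near}. The function $N^1_\rho$ vanishes unless $\rho\ls T$. The interval $[\rho,2\rho]$ meets $O(\rho)$ intervals $I_k$, all with $1+k\approx\rho$, so
$\|\sum_n[S^1]_n\|_{L^2(\rho,2\rho)}\ls B\rho^{3/2-p}$. Therefore
\begin{equation}\label{N}
\|N^1_\rho\|_{L^2(\R)}+\sup_{|\lambda|\le1}N^1_\rho(\lambda)\ls B\rho^{2-p}.
\end{equation}

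\emph{Step 3: the terms bounded in $\ell^2$.} Let $P_1$ be the projection on the time frequencies $J_1=[-1,1]$. For $\mu=2,4,8,\dots$ let $P_\mu$ be the projection on $J_\mu=\{\mu/2<|\lambda|\le\mu\}$. From
\[
\sup_I\,[f]_n^2\ls\mu\int_I[f]_n^2\,ds+\mu^{-1}\int_I[\partial_sf]_n^2\,ds
\]
and \eqref{res} we obtain
\[
\Big(\sum_n\sup_I\,[P_\mu\psi^i]_n^2\Big)^{1/2}\ls\mu^{1/2}\|D^i\|_{L^2(J_\mu)} .
\]
For $i=0$ the right side is $\ls\mu^{-1/6}BL$. For $i=1$ and $\mu\ge2$ it is
\[
\ls\mu^{-1/6}B\sum_{\rho\ls T}\rho^{7/3-p}\ls\mu^{-1/6}BL,
\]
by \eqref{N} and because $1/3<1/q$. These bounds can be summed in $\mu$.

\emph{Step 4: the term $P_1\psi^1$.} For $q\ge2$ and functions with values in a Hilbert space $\mathcal H$, the Hardy--Littlewood inequality states that
\[
\int\|f(t)\|^q_{\mathcal H}\,dt\ls\int\|\hat f(\lambda)\|_{\mathcal H}^q|\lambda|^{q-2}d\lambda .
\]
(The usual proof by Marcinkiewicz interpolation applies to vector-valued functions.) Taking $\mathcal H=H^1(I;H^\gamma(\Sp))$, we find
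\[
\sum_n\sup_I\,[P_1\psi^1]_n^q\ls\sum_{j=0}^2\|\partial_t^jP_1\psi^1\|^q_{L^q(\R;\mathcal H)}\ls\int_{-1}^1D^1(\lambda)^q|\lambda|^{q-2}d\lambda .
\]
Here, by \eqref{N},
\[
D^1(\lambda)\ls B\sum_{\rho\ls T}\rho^{3-p}(1+|\lambda|\rho)^{-2/3}.
\]
Since $q<3$, the $\rho$-th term has norm $\ls\rho^{2+1/q-p}$ in $L^q(|\lambda|^{q-2}d\lambda)$. If $p\ne2+1/q$, the triangle inequality gives the bound $BL$. If $p=2+1/q$ we sum first. Then $0<3-p=1-1/q<2/3$, so $D^1(\lambda)\ls B\min(T,|\lambda|^{-1})^{1-1/q}$, and the integral is $\ls B^q\log T$.

Since $\psi=\varpi^{1/2}u$ and $\varpi^{1/2}\approx1+k$ on $I$, the proof is complete.
\end{proof}

The next statement will be used twice: in the whole slab $\tau\le T$ for the lower bounds, and near the light cone for the upper bounds.

\begin{prop}\label{nl}
Let the data be smooth, $2\le q<3$, $T\ge2$, $1\le N\le\infty$ and $\nu=\min(T,N)^{\max(1/p-1/q,\,0)}$. There is $c>0$, independent of $T$ and $N$, such that if
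\begin{equation}\label{small}
\nu L_q(T)\,\ep^{p-1}\le c,
\end{equation}
then
\[
|U-\ep v|\ls\ep^pL_q(T)\,r^{-1}\qquad\text{in }\{t<T(\ep),\ \tau\le T,\ t^\sharp\le N\}.
\]
If moreover $N=\infty$, then $T(\ep)\ge T$.
\end{prop}

\begin{proof}
Let $\Theta_0$ be smooth, equal to $1$ on $]-\infty,0]$ and to $0$ on $[1,\infty[$, and put $\Theta=\Theta_0(\tau-T)\Theta_0(t^\sharp-N)$. Define
\[
W_0=0,\qquad W_{j+1}=\cG\big(G_1+\Theta|\ep v+W_j|^p\big).
\]
All the sources are supported in one compact set, on which $\tau\ge0$, $t^\sharp\ge-C$ and $r\ls T$. For each $k$, only $O(\min(T,N))$ indices $n$ contribute to their norm $|\cdot|_k$. By lemma \ref{loc}, \eqref{alg} and H\"older's inequality in $n$,
\[
\big|G_1+\Theta|\ep v+W_j|^p\big|_k\ls(1+k)^{-p}\big(\ep+\nu\|W_j\|_q\big)^p .
\]
Proposition \ref{lin} gives $\|W_{j+1}\|_q\le C_1L_q(T)(\ep+\nu\|W_j\|_q)^p$. If $2^pC_1c\le1$, induction shows that $\|W_j\|_q\le2^pC_1L_q(T)\ep^p$ for all $j$.

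In particular the $W_j$ are uniformly bounded, and $|x|^p$ is Lipschitz on their range. By the energy inequality they converge in the energy norm on bounded $\tau$-intervals. The limit satisfies $r|W|\ls\ep^pL_q(T)$, and $\ep v+W$ solves \eqref{fw} in $\{\tau\le T,\ t^\sharp\le N\}$. By uniqueness it coincides there with $U$ for $t<T(\ep)$. If $N=\infty$, then $u$ is bounded for $t<\min(T,T(\ep))$, because $\tau\le t$. Hence $T(\ep)\ge T$.
\end{proof}

\begin{proof}[Proof of the lower bounds in theorem \ref{main}]
Take $N=\infty$. For $p\le1+\sqrt2$ choose $q=\max(2,p)$. Then
\[
\nu L_q(T)=\begin{cases}T^{(1+2p-p^2)/p}&\text{if }p<1+\sqrt2,\\ (\log T)^{1/p}&\text{if }p=1+\sqrt2 .\end{cases}
\]
So \eqref{small} holds for $T=c'\ep^{-\beta}$ and for $T=\exp(c'\ep^{-p(p-1)})$ respectively. For $p>1+\sqrt2$ choose $1+\sqrt2<q<\min(p,3)$. Then $\nu L_q(T)=1$, and for small $\ep$ every $T$ is allowed.
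\end{proof}

\section{Blow up with small initial data for $p\in\,]1,1+\sqrt2]$}

Let $\varpi_+=r_+^2+a^2$ and
\[
z=t+h(r),\qquad h(r)=\int_r^\infty\frac{\varpi_+}{\Delta}\,dr .
\]
Then $h>0$, $h=O(1/r)$ at infinity, and $h\to\infty$ while $s+h$ stays bounded as $r\to r_+$. On functions of $(z,r)$,
\begin{equation}\label{boxz}
\Sigma\,\square_g=\Big(\frac{\varpi^2-\varpi_+^2}{\Delta}-a^2\sin^2\theta\Big)\partial_z^2+2\varpi_+\partial_z\partial_r-\partial_r\Delta\partial_r .
\end{equation}
The coefficients are smooth up to $r=r_+$, the first one is $O(r^2)$, and there is no first order term in $\partial_z$.

Fix a smooth function $X(r)\ge1$ on $[r_+,\infty[$ with $X=s$ for large $r$. There is a constant $D\ge1$ such that
\[
Z-X\ge1\quad\text{on }\supp U,\qquad\text{where } Z=z+D .
\]
Since $z\ge t$, and $z\ge h(r)$ for $t\ge0$, the set $\supp U\cap\{z\le R\}$ is compact in $\{t<T(\ep)\}\times\Omega$ whenever $R<T(\ep)$. Its volume is $\ls R^4$ for $R\ge1$. Thus no boundary terms arise at the horizon when we integrate by parts below.

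Let $\zeta\in[0,1]$ be smooth, equal to $1$ on $]-\infty,1/2]$ and to $0$ on $[1,\infty[$, and set $\zeta_R=\zeta(z/R)^{2p'}$. The derivatives of $\zeta_R$ are supported in $A_R=\{R/2\le z\le R\}$, and
\begin{equation}\label{cut}
|\partial_z\zeta_R|\ls R^{-1}\zeta_R^{1/p},\qquad |\square_g\zeta_R|\ls R^{-2}\zeta_R^{1/p}.
\end{equation}

\begin{prop}\label{crit}
Let $1<p\le1+\sqrt2$, $0<\ep\le1$, $1<T\le T(\ep)$ and $\|G\|_{L^1}\le C_0\ep$. Suppose that
\begin{equation}\label{mass}
\int_{A_R}|U|^p\,dV\ge c_0\,\ep^pR^{3-p}\qquad\text{for }R_0\le R<T .
\end{equation}
Then $T\le C\ep^{-\beta}$ if $p<1+\sqrt2$, and $T\le\exp(C\ep^{-p(p-1)})$ if $p=1+\sqrt2$. The constant $C$ depends on $c_0,C_0,R_0,D$, but not on $\ep$.
\end{prop}

\begin{proof}
\emph{The case $p<1+\sqrt2$.} Multiply \eqref{fw} by $\zeta_R$ and integrate by parts. By \eqref{cut} and Young's inequality,
\[
\int|U|^p\zeta_R\,dV\ls\ep+R^{4-2p'} .
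\]
As $\zeta_R=1$ on $A_{R/2}$, we get $\ep^pR^{3-p}\ls\ep+R^{4-2p'}$ for $2R_0\le R<T$. Hence $R\ls\ep^{-(p-1)/(3-p)}+\ep^{-\beta}$, and $(p-1)/(3-p)<\beta$.

\emph{The case $p=1+\sqrt2$.} Now $3-p=1/p'$, $1/p-p'=p'-3$ and $4/3<p'<2$. In the region $\mathcal D=\{z\ge0,\ Z-X\ge1\}$ consider
\[
\Phi=\int_{-1}^1(Z+\sigma X)^{-1/p'}d\sigma .
\]
This is a spherical mean of plane waves, so $\Phi_{ZZ}-\Phi_{XX}-2X^{-1}\Phi_X=0$. We have $\Phi\approx Z^{-1/p'}$, and the first and second derivatives of $\Phi$ in $(Z,X)$ are bounded by a multiple of
\[
E=Z^{-1}(Z-X)^{-1/p'} .
\]
For large $r$ one has $\partial_r\Delta\partial_r=(\varpi^2/\Delta)\partial_X^2+2r\partial_X$, and $2\varpi^2/(\Delta X)-2r=O(\log r)$. So \eqref{boxz} gives, in all of $\mathcal D$,
\[
|\square_g\Phi|\ls r^{-3/2}E .
\]
By \eqref{boxz} and \eqref{cut} we also have, for $R\ge D$,
\[
|\square_g(\Phi\zeta_R)-\zeta_R\square_g\Phi|\ls R^{-1}E\,\zeta_R^{1/p}1_{A_R}.
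\]
Note that $E^{p'}\Phi^{1-p'}\approx Z^{p'-3}(Z-X)^{-1}$, and that $\int(Z-X)^{-1}dr\ls\log(2+Z)$ on each slice $z=\text{const}$ of $\mathcal D$. Since $3p'/2>2$ and $p'<2$, it follows that
\[
\int_{\mathcal D}(r^{-3/2}E)^{p'}\Phi^{1-p'}dV\ls1,\qquad
\int_{\mathcal D\cap A_R}(R^{-1}E)^{p'}\Phi^{1-p'}dV\ls\log R .
\]
Multiply \eqref{fw} by $\Phi\zeta_R$ and integrate by parts. We absorb the term $U\zeta_R\square_g\Phi$ by Young's inequality and apply H\"older's inequality to the rest. For large $R<T$ this yields
\begin{equation}\label{J}
\int|U|^p\Phi\zeta_R\,dV\ls1+(\log R)^{1/p'}\Big(\int_{A_R}|U|^p\Phi\zeta_R\,dV\Big)^{1/p}.
\end{equation}
In particular, the left side is $\ls\log R$.

Put $Y_j=\int_{z\le2^j}|U|^p\Phi\,dV$. For $j\ge j_0$ and $2^{j+1}<T$, \eqref{mass} and \eqref{J} give
\[
Y_{j+1}-Y_j\gs\ep^p,\qquad Y_j\ls j,\qquad Y_j\ls1+j^{1/p'}(Y_{j+1}-Y_j)^{1/p}.
\]
Let $K$ be an integer with $2^{2K+1}<T$, and suppose that $K\ge C_2\ep^{-p}$ with $C_2$ large. Then $Y_K\gs\ep^pK$ is so large that the term $1$ can be dropped for $K\le j\le2K$. For these $j$, the numbers $y_j=Y_j/K$ satisfy $y_j\ls1$ and $y_{j+1}\ge y_j+cy_j^p$. Therefore
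\[
y_j^{1-p}-y_{j+1}^{1-p}\ge y_j^{1-p}\big(1-(1+cy_j^{p-1})^{1-p}\big)\gs1 .
\]
Summing, we get $K\ls y_K^{1-p}\ls\ep^{-p(p-1)}$. If instead $K<C_2\ep^{-p}$, the same bound holds because $p>2$. Hence $\log T\ls\ep^{-p(p-1)}$.
\end{proof}

\begin{proof}[Proof of the upper bounds in theorem \ref{main}]
By lemma \ref{rad} there are $N_0,c_1>0$ such that
\begin{equation}\label{radb}
\int_{|t-s|\le N_0}\int_{\Sp}|rv|^p\,d\omega\,dt\ge c_1\qquad\text{for all large }r .
\end{equation}
Fix $N<\infty$ so that $t^\sharp\le N$ on this set, and fix $q$ with $\max(2,p)<q<3$. We apply proposition \ref{nl} with these values, for which $\nu\ls1$, and with a time $T_1$ chosen as follows.

If $p=1+\sqrt2$, then $L_q=1$ and $T_1$ is arbitrary. If $p<1+\sqrt2$, then $L_q(T)\ls T^{\delta}$ for some $\delta<2+1/p-p=(p-1)/\beta$, because $q>p$. We take $T_1=\ep^{-\beta_1}$ with $\beta_1>\beta$ so close to $\beta$ that $\ep^{p-1}L_q(T_1)\to0$.

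In both cases $r(U-\ep v)=o(\ep)$ as $\ep\to0$, uniformly for $|t-s|\le N_0$, $r$ large and $t<T:=\min(T_1,T(\ep))$. So, for small $\ep$, \eqref{radb} holds for $U/\ep$ with $c_1/2$ in place of $c_1$, as long as $s+N_0<T$. For large $R$, the set $\{0.6R\le s\le0.9R,\ |t-s|\le N_0\}$ lies in $A_R$. Integrating over it gives \eqref{mass}, with $c_0$ and $R_0$ independent of $\ep$. By lemma \ref{loc}, $\|G\|_{L^1}\ls\ep$. Thus proposition \ref{crit} bounds $\min(T_1,T(\ep))$. For small $\ep$ in the subcritical case, and for large $T_1$ in the critical one, $T_1$ exceeds this bound. So the bound holds for $T(\ep)$.
\end{proof}

\section{Blow up with initial data of arbitrary size}

\begin{proof}[Proof of theorem \ref{large}]
We may take $\ep=1$. Suppose that the solution is global. Let $\Phi_1$ be the function of lemma \ref{phi1}, and let $R$ be large. Multiply \eqref{CP} by $\Phi_1\zeta_R$ and integrate over $t\ge0$. The terms containing $\partial_\varphi$ drop out, since $\Phi_1$ does not depend on $\varphi$. We obtain
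\[
\int_{t\ge0}|u|^p\Phi_1\zeta_R\,dV+I_0=\int_{t\ge0}u\,\square_g(\Phi_1\zeta_R)\,dV,
\]
where
\[
I_0=\int_{t=0}\Big(\frac{\varpi^2}\Delta-a^2\sin^2\theta\Big)(u_0+u_1)\Phi_1\,dr\,d\omega>0 .
\]
By \eqref{cut} and lemma \ref{phi1}, $|\square_g(\Phi_1\zeta_R)|\ls R^{-1}r^{-1}e^{X-z}1_{A_R}$. For large $R$ we have $u=U$ on $A_R\cap\{t\ge0\}$. The integral of $(r^{-1}e^{X-z})^{p'}$ over $A_R\cap\supp U$ is $\ls R^{3-p'}$, so H\"older's inequality gives
\[
I_0\ls R^{3/p'-2}\Big(\int_{A_R}|U|^pdV\Big)^{1/p}.
\]
This is \eqref{mass} with $\ep=1$ and $T=\infty$. As $G\in L^1$, it contradicts proposition \ref{crit}.
\end{proof}

\section{Appendix}

We begin with the radial equation at large distance.

\begin{lemma}\label{odel}
Let $V$ satisfy \eqref{V}, let $\lambda\ne0$ be real, and let $f\in L^2$ be supported in $[\rho,2\rho]$, $\rho\ge s_1$. Then \eqref{ode} has a unique solution. For any interval $I\subset[s_1,\infty[$ of bounded length,
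\[
\sup_{s\ge s_1}|y|+\langle\lambda\rangle^{-1}\|y'\|_{L^2(I)}\ls\frac{\rho\,N}{(1+|\lambda|\rho)^{2/3}},\qquad N=\rho^{1/2}\|f\|_{L^2},
\]
uniformly in $\lambda$, $\Lambda$ and $\rho$.
\end{lemma}

\begin{proof}
We may suppose $\lambda>0$. Since $V$ is integrable, the condition at infinity means that $y=Ae^{i\lambda s}+o(1)$ and $y'=i\lambda Ae^{i\lambda s}+o(1)$. Let $y_0$ be a real solution of the homogeneous equation with $y_0(s_1)=0$, normalized by $y_0=\sin(\lambda s+\delta)+o(1)$. Integrating $(y_0'y-y_0y')'=y_0f$, we find
\begin{equation}\label{A}
\lambda|A|=\Big|\int y_0f\,ds\Big| .
\end{equation}
This gives uniqueness, and hence existence.

\emph{Step 1: averages.} Let $E=|y'|^2+(\lambda^2-V)|y|^2$. Then $E(s_1)\ge0$ and $E'=|V'||y|^2-2\re(f\bar y')$. So both $\sup E$ and $\int|V'||y|^2$ are at most
\[
\cE=E(\infty)+2\int|fy'|\,ds .
\]
Averaging $E$ and using $V\le s|V'|$, we obtain for all $x\ge s_1$
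\begin{equation}\label{avg}
\frac1x\int_x^{2x}\big(|y'|^2+(\lambda^2+V)|y|^2\big)ds\ls\cE,\qquad |y(x)|\ls x\,\cE^{1/2}.
\end{equation}
The second bound follows from the first and $y(s_1)=0$. The same argument applies to $y_0$, with $\cE=\lambda^2$.

Let $s_*$ be the least number $\ge2\rho$ such that $V(s_*)\le\lambda^2$. If $s_*>2\rho$, then $V\gs\lambda^2s_*^2/\rho^2$ on $[\rho,2\rho]$, by \eqref{V}. In either case \eqref{avg} yields
\[
\frac1\rho\int_\rho^{2\rho}y_0^2\,ds\ls\frac{\lambda^2\rho^2}{(1+\lambda s_*)^2}.
\]
Then \eqref{A} gives
\begin{equation}\label{A2}
|A|\ls\frac{\rho N}{1+\lambda s_*}.
\end{equation}
Thus for $y$ we have $E(\infty)=2\lambda^2|A|^2\ls N^2$. Also $\int|fy'|\ls N\cE^{1/2}$ by \eqref{avg}. Hence $\cE\ls N^2$.

\emph{Step 2: $s\le2\rho$.} If $\lambda\rho\le1$, the bound for $|y|$ is in \eqref{avg}. Otherwise put $d=\rho(\lambda\rho)^{-2/3}$, so that $\lambda^{-1}\le d\le\rho$. The function $W=|y|^2$, extended by zero for $s<s_1$, is $C^1$, and
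\[
W''=4|y'|^2-2E-2\re(f\bar y)\ge-CN^2-2|fy| .
\]
By \eqref{avg}, $\int_{s\le4\rho}W\ls\rho N^2\lambda^{-2}=d^3N^2$ and $\int|fy|\ls N^2/\lambda$. Taylor's formula now gives
\[
W(s)\le\frac1{2d}\int_{s-d}^{s+d}W+d\int_{s-d}^{s+d}(W'')_-\ls d^2N^2 .
\]

\emph{Step 3: $s\ge s_*$.} Here $E$ is increasing and $V\le\lambda^2$, so each of the two terms of $E$ is at most $2\lambda^2|A|^2$. Let now $d=\lambda^{-1}(1+\lambda s_*)^{1/3}$. Since $sV$ decreases, $\lambda^2-V(s+d)\ge\lambda^2d/(s_*+d)$. Therefore
\[
|y(s)|\le|y(s+d)|+\sqrt2\,\lambda d|A|\ls|A|\big((1+s_*/d)^{1/2}+\lambda d\big)\ls|A|(1+\lambda s_*)^{1/3},
\]
and \eqref{A2} gives the bound.

\emph{Step 4: $2\rho\le s\le s_*$.} Here $f=0$ and $V\ge\lambda^2$, so $|y|^2$ is convex. It is thus bounded by its values at the end points.

Finally, multiply the equation by $\bar y$ and by the square of a cutoff adapted to $I$. Since $V\ge0$ and $\|f\|_{L^1}\le N$,
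\[
\int_I|y'|^2ds\ls\langle\lambda\rangle^2\sup|y|^2+N\sup|y| .
\]
As $\langle\lambda\rangle\rho(1+\lambda\rho)^{-2/3}\gs1$, the bound for $y'$ follows.
\end{proof}

Next we construct the positive solution used for data of arbitrary size.

\begin{lemma}\label{phi1}
There is a smooth solution $\Phi_1>0$ of $\square_g\Phi_1=0$ with $\partial_t\Phi_1=-\Phi_1$, $\partial_\varphi\Phi_1=0$ and
\[
\Phi_1+|g^{-1}(d\Phi_1,dz)|\ls r^{-1}e^{X-z}.
\]
\end{lemma}

\begin{proof}
Let $e_1(\theta)>0$ be the ground state of $-\Delta_{\Sp}-a^2\sin^2\theta$. Its eigenvalue satisfies $-a^2\le\Lambda\le0$. By \eqref{sep} with $\lambda=-i$ and $m=0$, the function $\Phi_1=e^{-t}\varpi^{-1/2}y(s)e_1(\theta)$ is a solution if
\[
y''=(1+V)y,\qquad V=\Delta\Lambda\varpi^{-2}+V_1 .
\]
Here $1+V>0$, $V$ is integrable on $\R$, and $V=O(\Delta)$ as $s\to-\infty$. The Volterra equation at $-\infty$ gives a solution such that $y$ and $y'$ are both $e^s(1+O(\Delta))$ there. It is positive by convexity, and $y+|y'|\ls e^s$ on $\R$ by Gronwall's inequality. Since $s+h-X$ is bounded, $\Phi_1+|\partial_s\Phi_1|\ls r^{-1}e^{X-z}$. Finally,
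\[
\Sigma\,g^{-1}(d\Phi_1,dz)=\frac\varpi\Delta\big(\varpi_+\partial_s\Phi_1-\varpi\Phi_1\big)+a^2\sin^2\theta\,\Phi_1,
\]
and near the horizon the bracket is $O(\Delta)\Phi_1$.
\end{proof}

It remains to show that a linear wave cannot fall entirely into the black hole. We use three facts on the analytic wave front set of a solution $w$ of $\square_gw=0$; note that $g$ is real analytic on $\R\times\Omega$.
\begin{itemize}
\item If a smooth function attains its maximum over $\supp w$ at a point where its differential is not zero, then this differential belongs to $WF_A(w)$ \cite[Theorem 8.5.6]{Ho2}.
\item $WF_A(w)$ consists of null covectors \cite[Theorem 8.6.1]{Ho2}.
\item $WF_A(w)$ is invariant under the null geodesic flow \cite{Ho1}.
\end{itemize}

\begin{lemma}\label{rad}
If $u_0,u_1\in C_0^\infty(\Omega)$ are not both zero, then \eqref{radb} holds for some $N_0,c_1>0$.
\end{lemma}

\begin{proof}
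We suppose that \eqref{radb} fails for all $N_0,c_1$, and we show that $w=0$.

\emph{Step 1: $w$ vanishes far away.} By assumption, and by the decay in (B), there is a sequence $s_j\to\infty$ such that $\varpi^{1/2}v(\cdot,s_j,\cdot)\to0$ in $L^1(\cC)$. Fix $s_2\ge s_1$ beyond the support of $G_0$, and let $\lambda\ne0$. Each coefficient $y$ of $\varpi^{1/2}\hat v(\lambda,s)$ solves $y''=(V-\lambda^2)y$ for $s\ge s_2$, and $y=Ae^{i\lambda s}+o(1)$ by (B). As $y(s_j)\to0$, we get $A=0$, hence $y=0$ for $s\ge s_2$. Thus
\begin{equation}\label{van}
w=0\qquad\text{for }t\ge1,\ s\ge s_2 .
\end{equation}

\emph{Step 2: $w$ is supported in a strip $|t+s|\le C$.} Let $\mathcal S$ be the projection of $\supp w$ on the $(t,s)$-plane; it is closed. Take a point of $\mathcal S$ lying on the boundary of an open disc disjoint from $\mathcal S$. Such points are dense in $\partial\mathcal S$. Above this point, $WF_A(w)$ contains a non-zero null covector $\xi_t\,dt+\xi_s\,ds$. The whole null geodesic that it generates lies in $\supp w$.

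Along the geodesic, $\xi_t$, $\xi_\varphi=0$ and Carter's constant $\Lambda=|\xi_\omega|^2+a^2\xi_t^2\sin^2\theta$ are conserved, and $\xi_s^2=\xi_t^2-\Delta\Lambda/\varpi^2$. Initially $\xi_\omega=0$, so $\Lambda\le a^2\xi_t^2$. Put $\delta(s)=a^2\Delta/\varpi^2$. Then $0\le\delta\le1/2$, $\int_\R\delta\,ds<\infty$, and
\[
(1-\delta)\xi_t^2\le\xi_s^2\le\xi_t^2,\qquad \frac{dt}{ds}=-\frac{\xi_t}{\xi_s}\,(1-\delta\sin^2\theta).
\]
In particular $\xi_s$ keeps its sign, and the geodesic is parametrized by $s\in\R$.

If $\xi_t\xi_s<0$, then $t\to\infty$ as $s\to\infty$, which contradicts \eqref{van}. So $\xi_t\xi_s>0$ and $|1+dt/ds|\ls\delta$. Hence $t+s$ has uniformly bounded variation along the geodesic. The geodesic crosses $t=0$ inside the support of the data, where $|s|$ is bounded. It follows that $\partial\mathcal S\subset\{|t+s|\le C\}$. Each of the half planes $\pm(t+s)>C$ is connected, misses $\partial\mathcal S$, and contains points of $\{t=0\}$ outside $\mathcal S$. So both are disjoint from $\mathcal S$.

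\emph{Step 3: the moments of $w$ vanish.} We pass to the ingoing coordinates $t_*=t+s$ and $\varphi_*=\varphi+\int a\Delta^{-1}dr$, in which
\[
-\Sigma\,\square_g=\partial_r\Delta\partial_r+2(\varpi\partial_{t_*}+a\partial_{\varphi_*})\partial_r+2r\partial_{t_*}+2a\partial_{t_*}\partial_{\varphi_*}+\Delta_{\Sp}+a^2\sin^2\theta\,\partial_{t_*}^2 .
\]
Let $w_j(r,\omega)=\int t_*^{\,j}\,w\,dt_*$. These functions are smooth up to $r=r_+$, because $w=v$ in the strip near the horizon. They are $O(1/r)$ at infinity, by (B) and the isometry $(t,\varphi)\mapsto(-t,-\varphi)$.

Suppose that $w_i=0$ for all $i<j$. Integrating the equation against $t_*^{\,j}$, we see that the coefficient $y(r)$ of $w_j$ on the spherical harmonic of indices $(\ell,m)$ satisfies
\[
(\Delta y')'+2iam\,y'-\ell(\ell+1)y=0 .
\]
This operator sends $r^n$ to $(n(n+1)-\ell(\ell+1))r^n$ plus lower powers, so it annihilates a polynomial of degree $\ell$. Its exponents at $r_+$ are $0$ and $-2iam/(r_+-r_-)$, so its solutions smooth at $r_+$ form a space of dimension one. Hence $y$ is a polynomial. As $y\to0$ at infinity, $y=0$.

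By induction all the $w_j$ vanish. Since $w$ has compact support in $t_*$, we conclude that $w=0$.
\end{proof}

\end{document}
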